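# The cover time of planar lattice domains with free, periodic or wired boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a limit law for the cover time of simple random walk on a planar lattice domain with free boundary, such as the square grid. This settles the remaining case of a conjecture of Louidor and Saglietti, for piecewise $C^2$ Lipschitz domains. The proof also treats periodic and wired boundaries, with the same constant. In all three cases we find the joint limit of the cover times of finitely many regions and prove uniform exponential tails. This gives the law of the last visited vertex and the third-order term of the expected cover time.

## 1. Introduction

Let $N$ be a large integer and $n=\log N$. We consider three families of graphs $\mathcal G_N=(V_N,E_N)$.

* **(F) Free.** $\Omega\subset\mathbb R^2$ is a bounded Lipschitz domain whose boundary consists of finitely many closed $C^2$ arcs meeting only at their endpoints. $\mathcal G_N$ is the largest component of $\mathbb Z^2\cap N\Omega$.
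* **(P) Periodic.** $\Omega=\mathbb R^2/\mathbb Z^2$ and $\mathcal G_N=(\mathbb Z/N\mathbb Z)^2$.
* **(W) Wired.** $\Omega\subset\mathbb R^2$ is any nonempty bounded open set. All points of $\mathbb Z^2$ within distance $1$ of $(N\Omega)^c$ are identified to one vertex, and loops are deleted.

Let $X$ be simple random walk on $\mathcal G_N$ with total jump rate one, and let $H_x$ be the hitting time of $x$. The cover time is $T_N=\max_xH_x$, attained at a vertex $x_N^*$. For $A\subset\Omega$ put
$$\tau_N(A)=\max_{x/N\in A}\frac{\pi H_x}{|E_N|\,n}-2n+\log n,\qquad \tau_N=\frac{\pi T_N}{|E_N|\,n}-2n+\log n .$$

### Previous results

On the torus, the first-order term of $T_N$ is due to Dembo, Peres, Rosen and Zeitouni [DPRZ]. The second-order term is due to Abe [Abe], following the Brownian result of Belius and Kistler [BK].

For simply connected wired domains, Louidor and Saglietti proved tightness [LS1] and then found the joint limit of the cover time and the last visited vertex [LS2]. They conjectured the same form of limit for periodic and free boundaries, where even tightness was open [LS2, §1.2.3].

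Zhou [Zho] has since obtained the limit law of $\tau_N$ on the torus. Dembo, Rosen and Zeitouni [DeRZ] obtained the limit law for Brownian motion on the torus. For free boundaries we know of nothing sharper than the general first-order theorems of Ding [Di] and Zhai [Zha].

### Results

Let $\mathfrak h$ be the Neumann, periodic or Dirichlet Gaussian free field (GFF) on $\Omega$, minus its average over $\Omega$. Thus $\langle\mathfrak h,1\rangle=0$, and when $\int\psi=0$,
$$\operatorname{Var}\langle\mathfrak h,\psi\rangle=\sup_u\Big\{2\int_\Omega\psi u-\frac1{2\pi}\int_\Omega|\nabla u|^2\Big\}.\tag{1}$$
Here $u\in H^1(\Omega)$ in cases (F) and (P), and $u\in H^1_0(\Omega)$ in case (W). With $\mathfrak h_\varepsilon$ the circle average, the critical chaos of $\mathfrak h$ on $\Omega$ is
$$Z(dx)=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\;\varepsilon^2e^{2\mathfrak h_\varepsilon(x)}\,dx .\tag{2}$$

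**Theorem 1.** There is one universal constant $\kappa\in(0,\infty)$ with the following property. In each of the cases (F), (P), (W) we have $0<Z(\Omega)<\infty$ almost surely, and the following hold uniformly in the starting vertex.

(a) Let $A_1,\dots,A_k\subset\Omega$ be disjoint Borel sets whose boundaries in $\Omega$ have zero area. For all $s_1,\dots,s_k\in\mathbb R$,
$$\mathbb P\big(\tau_N(A_j)\le s_j\text{ for all }j\big)\longrightarrow\mathbb E\exp\Big(-\kappa\sum_je^{-s_j}Z(A_j)\Big).$$

(b) There are $c,C>0$, depending on the model, such that $\mathbb P(|\tau_N|>s)\le Ce^{-cs}$ for all $s\ge0$ and all large $N$.

The limit in (a) is the law of the regional maxima of a Cox process with intensity $\kappa Z(dx)e^{-s}ds$.

**Corollary 2.** In all three cases,
$$(\tau_N,\;x_N^*/N)\Longrightarrow\big(\mathsf g+\log(\kappa Z(\Omega)),\;x^*\big).$$
Given $Z$, the variable $\mathsf g$ is standard Gumbel and $x^*$ is an independent point with law $Z/Z(\Omega)$. All moments of $\tau_N$ converge. In particular, with $\gamma$ Euler's constant,
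$$\mathbb ET_N=\frac{|E_N|}{\pi}\log N\,\Big(2\log N-\log\log N+\gamma+\mathbb E\log(\kappa Z(\Omega))+o(1)\Big).$$

The results transfer to discrete time, by the law of large numbers for the holding times and conditional Jensen. They also hold for the walk with rate one per edge used in [LS2], with $|E_N|/\pi$ replaced by $|V_N|/2\pi$. Indeed, the holding rates enter only in Lemma 9 and in the hitting-time bound used there and in §7, and those arguments are unchanged.

**What is new.**

* Case (F) is new in its entirety, including tightness.
* In case (P), Zhou's theorem is the case $k=1$, $A_1=\Omega$ of (a). We add the spatial law and the last visited vertex.
* In case (W), we extend the main theorem of [LS2] to all bounded open sets and to several regions. (In [LS2] the chaos describes the minima of the field, so the field there has the opposite sign to ours.)
* The exponential tails, the convergence of moments and the equality of the three constants are new.

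**Method.** We use one result from the preprint [LS2]: the description of the unvisited set in a wired square, stated as (Q7) below. We do not use [Zho] or [DeRZ]. A spatial Markov property (§4) transports (Q7) to the bulk of any of our graphs.

The free boundary needs a separate argument. It has about $N$ vertices at which the GFF has variance about $2n$, so it ties with the bulk at first order. We control it with a covering inequality valid on every network (§3) and a Gaussian estimate over all depths (§6).

The division of the walk into two phases, and the thinning of its unvisited set through the isomorphism theorem, come from [CLS, LS1].

## 2. Conventions and quoted results

Put
$$t_N(s)=2n^2-n\log n+sn,\qquad m_r=2\log r-\tfrac34\log(2\vee\log r).$$

Consider a finite connected network with conductances $c_{xy}$. Write $c(x)=\sum_yc_{xy}$, let $\mathcal E(u)=\sum_{\{x,y\}}c_{xy}(u(x)-u(y))^2$, and let $R$ be the effective resistance metric. Local time is normalised so that each visit to $x$ contributes an exponential variable of mean $1/c(x)$.

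Given a root $o$, let $G$ be the Green function killed at $o$, and let $h$ be the GFF with covariance $G$. *Root time* $t$ is the moment when the local time at $o$ passes $t$, and $L_t$ is the local time field at that moment. The excursions from $o$ form a Poisson process of intensity $dt\otimes\mathsf n$, and $\mathsf n(\text{hit }x)=1/G(x,x)$. For $D\not\ni o$, we write $G^D$, $h^D$, $\mathsf n^D$ for the same objects when all of $D^c$ is wired to $o$.

Lattice edges have conductance $1/2\pi$. We use standard estimates for harmonic functions in lattice squares [LL]. In particular, for a square $S$ of side $M$,
$$G^S(x,y)\le\log\frac M{1\vee|x-y|}+C,$$
with equality up to $O(1)$ when $x,y$ are at distance at least $cM$ from $\partial S$.

**(Q1) Ray–Knight and Eisenbaum isomorphisms** [MR, Ch. 8]. Let $a>0$, $t=a^2/2$ and $f=a+h$. For the walk started at $x_0$ and independent of $h$, and bounded measurable $\Psi$,
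$$\mathbb E\,\Psi(L_t+\tfrac12h^2)=\mathbb E\big[a^{-1}f(x_0)\Psi(\tfrac12f^2)\big].$$

**(Q2) Le Jan's isomorphism** [LJ]. There is a random field $\ell\ge0$, independent of $h^D$, such that $\ell+\frac12(h^D)^2$ has the law of $\frac12h^2$. It is the occupation field of the loops that meet $D^c$. Taking Laplace transforms gives, for $x\in D$,
$$\mathbb E\ell(x)=\tfrac12(G-G^D)(x,x),\qquad\mathbb P(\ell(x)=0)=\sqrt{G^D(x,x)/G(x,x)}.\tag{3}$$

**(Q3) Gaussian comparison** [Ch]. Say that a centred Gaussian vector $Y$ *dominates* another, $Y'$, if all its variances and increment variances are at least those of $Y'$. The interpolation proof of the Sudakov–Fernique inequality, with a zero coordinate adjoined, gives for $\beta>0$ and $\lambda\in\mathbb R$
$$\mathbb E\log\Big(1+\sum_ie^{\beta(Y'_i-\lambda)}\Big)\le\mathbb E\log\Big(1+\sum_ie^{\beta(Y_i-\lambda)}\Big).\tag{4}$$
Letting $\beta\to\infty$ yields
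$$\mathbb P(\max Y'\ge\lambda+1)\le\int_\lambda^\infty\mathbb P(\max Y\ge y)\,dy.\tag{5}$$

**(Q4) Bulk maximum** [DiRZ, Prop. 1.1]. On a lattice square of side $r$, let $\phi$ be the Dirichlet GFF of the concentric square of side $3r$, plus i.i.d. $\mathcal N(0,C_0)$ variables. For every subset $A$ and every $y\in\mathbb R$,
$$\mathbb P(\max_A\phi\ge m_r+y)\le C(|A|/r^2)^{1/2}(1+y_+)e^{-2y}.$$
This field has variance $\log r+C_0+O(1)$ and increment variance $2\log|x-x'|+2C_0+O(1)$.

**(Q5) Ballot estimate** [Sh, App. A]. For a centred Gaussian random walk $S$, $b\ge0$ and $y\in\mathbb R$,
$$\mathbb P\big(\min_{i\le l}S_i\ge-b,\ S_l\in[y,y+1]\big)\le C(1+b)(1+b+|y|)(1+l)^{-3/2}.$$

**(Q6) Critical chaos** [Po, BL]. For the Dirichlet GFF of a square $S$, with no mean subtracted, the limit (2) exists vaguely in probability. Call it $Z^S$. It is a constant multiple of the measure used in [LS2]. Almost surely it charges every nonempty open set, and it gives no mass to a fixed set of zero area. Dilating $S$ by $\epsilon$ multiplies the measure by $\epsilon^4$.

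Locally $\mathfrak h$ is a Dirichlet GFF plus a harmonic function $\Phi$. Hence $Z$ exists and is locally $e^{2\Phi}Z^S$.

**(Q7) The wired square** [LS2, the theorem "Phase A", for the unit square]. There are $\kappa\in(0,\infty)$ and $\beta\in(0,\frac12)$ with the following property. Let $S_M=\{2,\dots,M-2\}^2$ and $r=(\log M)^\beta$. Run the walk on $S_M$ with wired boundary, from the root, until root time $m_M^2/2$.

Apart from $o_{\mathbb P}(\sqrt{\log M})$ points, its unvisited set is a union of clusters of diameter at most $e^r$, at mutual distance at least $Me^{-r}$. If $x_C$ is a point of the cluster $C$, then in the vague topology
$$(\log M)^{-1/2}\sum_C\delta_{x_C/M}\Longrightarrow\kappa Z^{(0,1)^2}.$$
This $\kappa$ is the constant of Theorem 1.

## 3. A covering inequality for all networks

**Theorem 3.** For each $p\ge1$ there is $C_p$ such that the following holds in every rooted network, from every starting point. Let $g\ge C_p$ and $a>0$, and let $A$ be a set on which $G(x,x)\le g$. Put $\mathcal N=\#\{x\in A:h(x)\ge a-1\}$. Then
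$$\mathbb P\big(A\text{ is not covered at root time }\tfrac12a^2+\tfrac12g\log g\big)\le C_p\big[\mathbb P(\mathcal N\ge1)+\sqrt g\,\mathbb P(\mathcal N\ge g^p)\big].$$

*Proof.* We may start the walk at $o$. Put $t=\frac12g\log g$ and $q=p+1$. Let $P(U)$ be the probability that a deterministic set $U\subset A$ is not covered at root time $t$. We first prove that
$$P(U)\le C\,\mathbb P(\min_U|h|\le1)\qquad\text{if }1\le|U|\le g^q.\tag{6}$$

The probability on the right is at least $cg^{-1/2}$. Points with $G(x,x)\le g/(2q+2)$ contribute at most $g^qg^{-q-1}$ to the left side, so we may discard them. Thus $cg\le G(x,x)\le g$ on $U$.

*Covering a ball.* For $x\in U$ let $U(x,r)=\{y\in U:R(x,y)\le r\}$, and put $\lambda=(q+1)r\log g$. A point of this ball is still unvisited when the local time at $x$ reaches $\lambda$ with probability at most $e^{-\lambda/r}=g^{-q-1}$.

We also have $\mathbb Ee^{-\theta L_t(x)}=\exp(-t\theta/(1+\theta G(x,x)))$. For $\lambda\le t$, Chernoff's bound gives $\mathbb P(L_t(x)\le\lambda)\le e^{-(\sqrt t-\sqrt\lambda)^2/g}$. Hence
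$$P(U(x,r))\le2g^{-1/2+\sqrt{2(q+1)r/g}}.$$
This is at most $Cg^{-1/2}$ for $r_0=g/\log^2g$. It is at most $2g^{-3/8}$ for $r_1=g/(128(q+1))$.

*A sparse subset.* Let $b=\lceil g^{1/8}\rceil$. Choose $W\subset U$ maximal subject to two conditions: its points are more than $r_0$ apart, and each ball $U(x,r_1/3)$ contains at most $b$ of them. Call such a ball *full* if it contains exactly $b$.

By maximality, each point of $U$ is within $r_0$ of $W$ or lies in a full ball. A maximal disjoint family of full balls has at most $|W|/b$ members, and the concentric balls of radius $r_1$ cover all full balls. Therefore
$$P(U)\le C|W|g^{-1/2}+2|W|b^{-1}g^{-3/8}\le C|W|g^{-1/2}.$$

*Second moment.* Let $S=\#\{x\in W:|h(x)|\le1\}$, so that $\mathbb ES\asymp|W|g^{-1/2}$. Effective conductance is subadditive in the target set, so
$$\operatorname{Var}(h(y)\mid h(x))=R(y,\{x,o\})\ge\tfrac12\min\{R(x,y),G(y,y)\}.$$
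For $x\in W$ it follows that
$$\sum_{y\in W\setminus\{x\}}\mathbb P\big(|h(y)|\le1\mid h(x)\big)\le Cb\,r_0^{-1/2}+C|W|g^{-1/2}\le C(1+\mathbb ES).$$
Thus $\mathbb ES^2\le C\,\mathbb ES\,(1+\mathbb ES)$ and $\mathbb P(S>0)\ge c\min(1,\mathbb ES)$. This proves (6).

Now let $U$ be the part of $A$ that is unvisited at root time $a^2/2$, and let $h$ be independent of $U$. By (Q1) and symmetry, $S'=\#\{x\in U:|h(x)|\le1\}$ is stochastically dominated by $\mathcal N$.

Given $U$, the variable $S'$ is at most $|U|$ and has mean at least $2c|U|g^{-1/2}$. So it exceeds $c|U|g^{-1/2}$ with probability at least $cg^{-1/2}$. Hence
$$\mathbb P(|U|>g^q)\le C\sqrt g\,\mathbb P(\mathcal N\ge g^p).$$
On $\{|U|\le g^q\}$, apply (6) to the later excursions and use $\mathbb P(S'\ge1)\le\mathbb P(\mathcal N\ge1)$. ∎

## 4. A spatial Markov property

This section gives a quantitative form of the Markov property of loop soups [We]. It draws on their links with the Ising model [LW] and with boundary excursions [ALS].

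Let $D\not\ni o$ and $F=D^c$. For the walk jumping at rates $c_{xy}$ and for $x,y\in D$, define the path measure
$$\mathsf W_{xy}=\int_0^\infty\mathbb P_x\big(X[0,s]\in\cdot\,,\ X_s=y,\ s<H_F\big)\,ds.$$
Extend any $u:F\to\mathbb R$ harmonically to $D$, and put
$$b_u(x)=\sum_{z\in F}c_{xz}u(z),\qquad\nu_u=\tfrac12\sum_{x,y\in D}b_u(x)b_u(y)\mathsf W_{xy}.$$
For a constant $a$ we have $\nu_a=\frac12a^2\mathsf n^D$.

If $u\ge0$, let $Q_u$ be the law of the occupation field of a Poisson process with intensity $\nu_u$. Since $G^Db_u=u$, this field has mean $\frac12u(x)^2$ and covariance $u(x)u(y)G^D(x,y)$.

For signed $u$, define $Q_u$ by the same compound Poisson series. It is a signed measure of total mass one. Writing $\nu(1)$ for the total mass of $\nu$, the total variation of $Q_u$ satisfies
$$\|Q_u\|\le e^{\nu_{|u|}(1)-\nu_u(1)}.\tag{7}$$

**Proposition 4.** Suppose that $\Gamma\subset F$ contains the outer boundary of $D$. Suppose also that the outer boundary of each component of $D$ is connected within $\Gamma$ by edges of conductance at least $c_*$. Start the walk at $x_0\in F$.

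Let $f=a+h$, and let $\Lambda=L_{a^2/2}+\ell$, where $\ell$ is as in (Q2) and independent of the walk. For $b>0$ put $\mathcal A=\{f\ge b\text{ on }\Gamma\}$. Then the law of $(\Lambda|_F,\Lambda|_D)$ differs from
$$\mathbb E\big[a^{-1}f(x_0)1_{\mathcal A}\;\delta_{f^2|_F/2}\otimes Q_{f|_F}\big]$$
in total variation by at most
$$C\big(1+G(x_0,x_0)/a^2\big)^{1/2}\big(\mathbb P(\mathcal A^c)^{1/2}+|\Gamma|e^{-2c_*b^2}\big).$$

*Proof.* For $\lambda\ge0$ on $D$, let $G^D_\lambda=((G^D)^{-1}+\lambda)^{-1}$. Gaussian integration gives
$$\frac{\mathbb Ee^{-\frac12\langle\lambda,(h^D+u)^2\rangle}}{\mathbb Ee^{-\frac12\langle\lambda,(h^D)^2\rangle}}=\exp\big(-\tfrac12\langle b_u,(G^D-G^D_\lambda)b_u\rangle\big).$$
By the Feynman–Kac formula, this is the Laplace transform of $Q_u$.

The density of $f|_F$ at $u$, where $u(o)=a$, is proportional to
$$\exp\Big(-\tfrac12\sum_{z\in F}c(z)u(z)^2+\sum_{\{z,w\}\subset F}c_{zw}u(z)u(w)+\nu_u(1)\Big).\tag{8}$$
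By (7), this density times $\|Q_u\|$ is at most the density at $|u|$. So the signed measures below are finite.

Combine (Q1) and (Q2), condition on $f|_F$, and cancel the Laplace transform of $\frac12(h^D)^2$. This gives
$$\operatorname{Law}(\Lambda)=\mathbb E\big[a^{-1}f(x_0)\;\delta_{f^2|_F/2}\otimes Q_{f|_F}\big].\tag{9}$$

Let $\mathcal A'=\{|f|\ge b\text{ on }\Gamma\}$. The contribution of its complement to (9) is a restriction of $\operatorname{Law}(\Lambda)$. It is therefore a positive measure, of mass at most $\mathbb E[a^{-1}|f(x_0)|;\mathcal A^c]$.

Call the signs $\sigma$ of $f|_F$ *good* if they are constant on the outer boundary of each component of $D$. In that case $Q_{f|_F}$ is a probability measure. So good signs on $\mathcal A'\setminus\mathcal A$ obey the same bound.

It remains to treat bad signs on $\mathcal A'$. Condition on $|f|=v$ on $F$. By (8), the law $p$ of the signs is proportional to $q(\sigma)e^{\nu_{\sigma v}(1)}$, where $q$ is the Ising law with couplings $J_{zw}=c_{zw}v(z)v(w)$ and $\sigma(o)=1$. The normalising constant is at least $q(\text{good})e^{\nu_v(1)}$. By (7),
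$$\sum_{\sigma\text{ bad}}p(\sigma)\|Q_{\sigma v}\|\le q(\text{bad})/q(\text{good}).$$

If the edge $zw$ is deleted, Griffiths' first inequality shows that the odds of $\sigma(z)\ne\sigma(w)$ are at most one. Restoring the edge multiplies these odds by $e^{-2J_{zw}}$. Summing over a spanning forest of the edges in the hypothesis gives $q(\text{bad})\le|\Gamma|e^{-2c_*b^2}$. We may assume this is at most $\frac12$, since otherwise the claim is trivial. Cauchy–Schwarz completes the proof. ∎

We also need to compare different boundary values. For $K\subset D$, keep only the paths that hit $K$, and cut each one at its first and last visits to $K$. This does not change occupation times on $K$. Decomposing at those two visits shows that $\nu_u$ becomes
$$\nu_u^K=\tfrac12\sum_{x,y\in K}e_u(x)e_u(y)\mathsf W_{xy},$$
where
$$e_u(x)=\sum_yc_{xy}w_u(y),\qquad w_u(y)=\mathbb E_y[u(X_{H_F});H_F<H_K].$$
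For $K=\{x\}$ we have $e_u(x)=u(x)/G^D(x,x)$, and so
$$\nu_u(\text{hit }x)=\frac{u(x)^2}{2G^D(x,x)}.\tag{10}$$

**Lemma 5.** Let $K\subset K'\subset D$ be concentric lattice squares whose sides have fixed, distinct proportions. If $\varphi$ is harmonic in $D$ and $a$ is a constant, then on $K$
$$|e_{a+\varphi}-ae_1|\le C\,(\max_{K'}|\varphi|)\,e_1.$$

*Proof.* We have $w_\varphi(y)=\varphi(y)-\mathbb E_y[\varphi(X_{H_K});H_K<H_F]$, so $|w_\varphi|\le2\max_{K'}|\varphi|$ on $K'$. On the outermost layer of $K'$ we have $w_1\ge c$. Both functions vanish on $K$. The maximum principle gives $|w_\varphi|\le C(\max_{K'}|\varphi|)w_1$ on $K'$, and the claim follows by linearity. ∎

## 5. Potential theory on $\mathcal G_N$

### 5.1 A macroscopic root

In case (W) the root is the wired vertex, and we put $B=\emptyset$. In the other cases we create a root without changing the walk outside one square. This is a reversible version of Nummelin splitting.

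Fix a closed square in $\Omega$, and let $B$ be the set of lattice points of its dilation by $N$. Let $p_z$ be the exit law from $B$ for the walk started at $z$, and let $\mu$ be this law for $z$ at the centre.

The trace of $X$ on $V_N\setminus B$ is the network walk with conductances
$$\hat c_{xy}=c_{xy}+\sum_{x'\in B}c_{xx'}p_{x'}(y).$$
Let $B'$ be the concentric square of half the side, and let $e$ be its equilibrium measure in $B$. Its total mass is at least $c$. Harnack's inequality gives $p_z\ge c\mu$ for $z\in B'$. The walk from $x'$ hits $B'$ before leaving $B$ with probability $\sum_zG^B(x',z)e(z)$. Therefore
$$\sum_{x'\in B}c_{xx'}p_{x'}(y)\ge c\mu(y)\sum_{z\in B'}e(z)p_z(x)\ge c_0\mu(x)\mu(y),$$
with $c_0>0$ independent of $N$.

Define a network on $(V_N\setminus B)\cup\{o\}$. It has conductance $\hat c_{xy}-c_0\mu(x)\mu(y)$ between $x\neq y$, and conductance $c_0\mu(x)$ between $x$ and $o$. By the star–mesh transformation, its walk has the same trace on $V_N\setminus B$ as $X$. We couple the two walks so that these traces, with their local times, agree. If $X$ starts in $B$, we condition on its exit point.

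From now on $G$, $\mathsf n$ and root time refer to this network. Its GFF is the restriction of the field $h$ on $V_N$ with density proportional to
$$\exp\big(-\tfrac12\mathcal E(u)-\tfrac12c_0\langle\mu,u\rangle^2\big).$$
Thus the increments of $h$ are those of the GFF of $\mathcal G_N$, and $\langle\mu,h\rangle$ is independent of them, with variance $1/c_0$. We write $G$ also for the covariance of this extension.

### 5.2 Geometry in case (F)

Call the endpoints of the boundary arcs *corners*. Let $d_x$ be one plus the distance from $x$ to $N\partial\Omega$. Let $\rho_x$ be one plus the distance from $x$ to the nearest corner of $N\Omega$.

A bounded Lipschitz domain is uniform. Thus two points $x,y$ at distance at least $d$ from its boundary are joined by a curve of length $O(|x-y|)$ that stays at distance at least $cd$ from the boundary. In particular, all lattice points of $N\Omega$ with $d_x\ge C$ belong to $V_N$.

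Every vertex of $V_N$ is at bounded graph distance from such a point. To see this, first leave a bounded neighbourhood of the corners along a self-avoiding path, and then move in the lattice direction closest to the inner normal. Consequently,
$$\text{vertices at bounded Euclidean distance are at bounded graph distance.}\tag{11}$$

For a corner $z$ and $M\in\{1,2,4,\dots\}$, let $V_{z,M}$ be the set of vertices with nearest corner $z$ and $M\le\rho_x<2M$. Only $M\le CN$ occur. Put $j_M=\log_+(N/M)$.

**Lemma 6.** In case (F) there are linear functionals $\xi_{z,M}$ of $h$ such that, for $x\in V_{z,M}$,
$$\operatorname{Var}\xi_{z,M}\le C(1+j_M),\qquad\operatorname{Var}(h(x)-\xi_{z,M})\le2\log M-\log d_x+C,\tag{12}$$
$$G(x,x)\le2n-\log d_x+C(1+j_M).\tag{13}$$
If $0<|x-y|\le C'\min(\rho_x,\rho_y)$, then, with $C$ depending on $C'$,
$$R(x,y)\le2\log|x-y|+\log_+\frac{|x-y|}{d_x}+\log_+\frac{|x-y|}{d_y}+C.\tag{14}$$

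*Proof.* Let $\omega,\omega'$ be probability measures on $V_N$. By Thomson's principle, $\operatorname{Var}\langle\omega-\omega',h\rangle$ is at most the energy $2\pi\sum_e\theta(e)^2$ of any flow $\theta$ from $\omega$ to $\omega'$. We obtain flows from vector fields by taking fluxes through the sides of the unit cells centred at lattice points.

Call a disc $\Delta$ *admissible* if its radius exceeds a large constant and its distance from $(N\Omega)^c$ is at least $1$. Let $\omega_\Delta(v)$ be the fraction of its area that lies in the cell of $v$. This measure is supported on $V_N$.

*Disc to disc.* Take two admissible discs with radii of order $r$, at distance $O(r)$. Contract the first by a constant factor, slide it along a curve given by uniformity, and expand it to the second. The transported mass defines a flow between their measures. It has size $O(1/r)$ and is supported within distance $O(r)$ of the discs.

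*Point to disc.* Let $x$ be a lattice point in an admissible disc of radius $r$, at distance $d\ge1$ from its boundary. Put the origin at the centre, let $x^*=r^2x/|x|^2$, and set
$$J(w)=\frac1{2\pi}\Big(\frac{w-x}{|w-x|^2}+\frac{w-x^*}{|w-x^*|^2}-\frac w{r^2}\Big).$$
The middle term is omitted if $x=0$. This field is tangent to the circle and has divergence $\delta_x-1/(\pi r^2)$ in the disc.

Write $s=|w-x|$. Since $|w-x^*|\ge\max(s,d)$, we have
$$|J|\le\frac1{2\pi s}+\frac Cd\quad(s\le d),\qquad |J|\le\frac1{\pi s}+\frac Cr\quad(s>d).$$
The circle of radius $s>d$ about $x$ has length at most $\pi(s+d)$ inside the disc. Hence
$$2\pi\int_{s\ge1}|J|^2\le\log d+2\log(r/d)+C.$$
Discretisation adds $O(1)$: interior cells give errors $O(s^{-3})$, and cells on the boundary circle give errors $O(s^{-2})$. We obtain a flow from $x$ to $\omega_\Delta$ with energy at most $2\log r-\log d+C$, and with size $O(1/(1+s))$.

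*Choosing the disc.* Suppose that $d_x\ge3$ and $C\le r\le c\rho_x$. The boundary arcs have curvature $O(1/N)$, and there are no cusps. So $N\Omega$ contains a disc of radius $r$ that contains $x$ and is either centred at $x$ or tangent at a boundary point nearest to $x$. Reduce its radius by one. The resulting flow $\theta_{x,r}$ has energy at most
$$\log r+\log_+(r/d_x)+C.$$
If $d_x<3$, prepend a path of bounded length. The scalar product of $\theta_{x,r}$ with any flow of size $O(1/r)$ is $O(1)$.

For (14), take $r=c|x-y|$ with $c$ small, so that $\theta_{x,r}$ and $\theta_{y,r}$ have disjoint supports, and join the two discs. Bounded values of $|x-y|$ are covered by (11).

For (12), choose an admissible disc $\Delta_M$ of radius $cM$ within distance $M$ of the corner, and set $\xi_{z,M}=\langle\omega_{\Delta_M},h\rangle$. Joining the disc of $\theta_{x,cM}$ to $\Delta_M$ gives the second bound.

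Next join $\Delta_M,\Delta_{2M},\dots$ successively, and finally join to a disc of radius $cN$ in $B$. Since $\mu\le C/N$, spreading mass along the rows and columns of $B$ joins that disc to $\mu$ by a flow of size $O(1/N)$. At distance $s$ from the corner, the whole chain has size $O(1/(M+s))$. Its energy is therefore $O(1+j_M)$, and its scalar product with $\theta_{x,cM}$ is $O(1)$. This proves the first bound in (12), and also (13).

For bounded $M$, use the functional of the first admissible scale and apply (11). ∎

In particular,
$$G(x,x)\le n+C,\qquad R(x,y)\le2\log|x-y|+C\quad(x\ne y)\tag{15}$$
on $\{d_x\ge\eta N\}$, with $C$ depending on $\eta$. In case (P), the same flows with discs centred at $x$ and $y$ give (15) everywhere. In case (W), it holds everywhere by Rayleigh monotonicity. In all cases $G$ and $R$ are $O(n)$.

### 5.3 Macroscopic limits

**Lemma 7.** The spectral gap of $X$ is at least $cN^{-2}$. If $\psi\in C_c(\Omega)$ has integral zero, and $\psi_N(x)$ is its integral over the rescaled cell of $x$, then $\operatorname{Var}\langle\psi_N,h\rangle\to\operatorname{Var}\langle\mathfrak h,\psi\rangle$.

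*Proof.* The gap bound is standard on the torus. In case (W) it follows from the Dirichlet eigenvalue of a surrounding square.

In case (F), extend a function to the lattice points within distance $2$ of $N\Omega$ by its value at a nearest vertex. By (11), this multiplies its energy by a bounded factor. Interpolate linearly on triangles and apply the Poincaré inequality of $N\Omega$. Values at vertices near the boundary are compared with interior values along bounded paths.

For the second claim, use
$$\operatorname{Var}\langle\psi_N,h\rangle=\sup_u\{2\langle\psi_N,u\rangle-\mathcal E(u)\}.$$
Smooth test functions show that the lower limit is at least (1).

By the Poincaré inequality, the maximisers have bounded energy. After normalising constants, their rescaled interpolations converge along a subsequence, weakly in $H^1_{\rm loc}(\Omega)$, to an element of $H^1(\Omega)$. In case (W), set the maximiser to zero within distance $3$ of $(N\Omega)^c$. This multiplies its energy by a bounded factor, so the limit lies in $H^1_0(\Omega)$. Lower semicontinuity of the energy shows that the upper limit is at most (1). ∎

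Let $\mathcal D$ be a finite union of open axis-parallel squares. Assume that their closures are disjoint, lie in $\Omega$, and avoid the square defining $B$. Let $D$ be a union of lattice squares approximating $N\mathcal D$. Let $K\subset\mathcal D$ be a union of smaller concentric closed squares, and put $K_N=\mathbb Z^2\cap NK$. A bar will denote the average over $K$ or $K_N$.

Write $h=h^D+\varphi$ on $D$ and $\mathfrak h=\mathfrak h^{\mathcal D}+\Phi$ on $\mathcal D$, with $\varphi$ and $\Phi$ harmonic. The field $\Phi-\bar\Phi$ is independent of the Dirichlet field $\mathfrak h^{\mathcal D}$.

**Lemma 8.** For $x,y\in K_N$,
$$G(x,y)=G^D(x,y)+O(1)=\log\frac N{1\vee|x-y|}+O(1).\tag{16}$$
The rescaled fields $\varphi$ are tight for local uniform convergence on $\mathcal D$, and $\varphi-\bar\varphi\Rightarrow\Phi-\bar\Phi$.

*Proof.* By (15), $\operatorname{Var}\varphi(x)=(G-G^D)(x,x)$ is bounded on compact subsets of $\mathcal D$. This gives (16). With interior estimates for harmonic functions it also gives tightness.

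For $\psi\in C_c(\mathcal D)$ of integral zero,
$$\operatorname{Var}\langle\psi_N,\varphi\rangle=\operatorname{Var}\langle\psi_N,h\rangle-\operatorname{Var}\langle\psi_N,h^D\rangle.$$
This converges to $\operatorname{Var}\langle\Phi,\psi\rangle$, by Lemma 7 and its standard analogue for squares. That identifies the limit. ∎

### 5.4 Real time and root time

Let $\Theta$ be the average local time on $K_N$. Write $\Theta^{\rm ro}(t)$ for its value at root time $t$, and $\Theta^{\rm re}(t)$ for its value at real time $|E_N|t/\pi$.

If $\Theta^{\rm ro}(t')<\Theta^{\rm re}(t)$, then every vertex outside $B$ visited by the first of these times is visited by the second. The same holds with the roles reversed.

**Lemma 9.** The following hold uniformly in the starting point.

(i) For $t\le C_1n^2$, both $\mathbb Ee^{|\Theta^{\rm re}(t)-t|/n}$ and $\mathbb Ee^{|\Theta^{\rm ro}(t)-t|/n}$ are bounded.

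(ii) The increment of $\Theta^{\rm ro}$ over a root-time interval of length $t$ has mean $t$ and variance $O(t)$.

(iii) If $t\le3n^2$ and $\operatorname{Leb}(\Omega\setminus K)\le\delta\le\frac12\operatorname{Leb}\Omega$, then
$$\mathbb E(\Theta^{\rm re}(t)-t)^2\le(C_\Omega\delta+o(1))n^2,$$
where $C_\Omega$ depends only on $\Omega$.

*Proof.* Let $\psi$ be the uniform probability on $K_N$. By (16) and the maximum principle, $\|G\psi\|_\infty\le C$. Kac's moment formula gives $\mathsf n(\Theta)=1$ and $\mathsf n(\Theta^k)\le k!\,C^{k-1}$. It also bounds by $k!\,C^k$ the $k$-th moment of the contribution made before the first visit to $o$. The exponential formula for Poisson processes now gives the statements about $\Theta^{\rm ro}$.

Let $\varpi$ be the stationary law of $X$ and $\lambda_1$ its gap. Put $v=1_{K_N}-\varpi(K_N)$ and $T=|E_N|t/\pi$. Then
$$\Theta^{\rm re}(t)-t=\frac\pi{2|K_N|}\int_0^Tv(X_s)\,ds.$$
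By the commute time identity, all mean hitting times are $O(N^2n)$. Hence [AF, Ch. 2]
$$\int_0^\infty\Big(\frac{p_s(x,x)}{\varpi(x)}-1\Big)ds=\mathbb E_\varpi H_x\le CN^2n.$$
The integrand is decreasing, so it is $O(n)$ at $s=N^2$. By the gap bound, the law of $X$ at time $N^2\sqrt n$ has density $1+o(1)$ with respect to $\varpi$, uniformly. The time before that contributes only $O(\sqrt n)$ to $\Theta^{\rm re}(t)-t$. So we may start from $\varpi$.

The integral of $v$ then has variance at most $2T\varpi(K_N^c)/\lambda_1$, which gives (iii).

For $|\theta|\le\lambda_1/2$, split a test function into its mean and its centred part. This shows that the top eigenvalue of the generator plus $\theta v$ is at most $2\theta^2/\lambda_1$. By Feynman–Kac, $\mathbb E_\varpi e^{\theta\int_0^Tv}\le e^{2T\theta^2/\lambda_1}$. Taking $\theta=\pm\pi/(2|K_N|n)$ gives (i). ∎

## 6. The maximum of the free field

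**Proposition 10.** There are a partition $V_N=V^1\cup V^2\cup V^3$ and numbers $a_i\in[2n-C\log n,2n]$ and $g_i\in[n,Cn]$ such that
$$G(x,x)\le g_i\text{ on }V^i,\qquad\tfrac12a_i^2+\tfrac12g_i\log g_i\le t_N(1),\tag{17}$$
and the following hold.

(a) $\mathbb P(\max_{V^i}h\ge a_i+y)\le Ce^{-cy}$ for $y\ge0$.

(b) For each $y\in\mathbb R$,
$$\lim_{\delta\to0}\limsup_{N\to\infty}\ \sup_{A\subset V^i,\ |A|\le\delta N^2}\mathbb P(\max_Ah\ge a_i+y)=0.$$

(c) For each $C_1$ there is $p$ such that
$$\mathbb P\big(\#\{x:h(x)\ge2n-C_1\log n\}\ge n^p\big)\le C/n.$$

*Proof.* In cases (P) and (W), take $V^1=V_N$, $a_1=m_N$ and $g_1=n+C$. By (15), $h$ is dominated by the field of (Q4) on a square of side $CN$, if $C_0$ is large. Then (5) gives (a) and (b), and a first moment bound gives (c). We turn to case (F).

*Step 1: one layer.* Fix $z$ and $M=2^lr$, with $r\ge1$ dyadic and $l\ge0$. Consider the layer $\{x\in V_{z,M}:r\le d_x<2r\}$. Assign to each of its vertices a nearest boundary point. This splits the layer into boundedly many pieces, each projecting into one boundary arc of length at most $M$. Fix one piece.

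Cut its arc into $2^l$ equal parts, indexed in order by the leaves $v$ of a binary tree. The vertices projecting to one part lie in a square of side $6r$.

Let $U$ be the branching random walk on this tree with $\mathcal N(2\log2,\,2\log2)$ increments. Let $\phi_v$ be independent copies of the field (Q4) on these squares. For $x$ projecting to $v$, put
$$Y(x)=2l\log2-U(v)+\phi_v(x).$$
This centred field has variance $2\log M-\log r+C_0+O(1)$.

Suppose that the leaves of $x$ and $y$ have their last common ancestor $i\ge1$ generations back. Then $|x-y|\le C2^ir$, and
$$\operatorname{Var}(Y(x)-Y(y))=2\log r+4i\log2+2C_0+O(1).$$
Within one leaf, the increment variance is $2\log|x-y|+2C_0+O(1)$. By (12) and (14), $Y$ dominates $h-\xi_{z,M}$ on the piece when $C_0$ is large.

The sums $\sum_{|v|=i}e^{-U(v)}$ form a martingale of mean one, so $\mathbb P(\min U<-b)\le e^{-b}$. Tilting one branch by $e^{-U}$ turns it into a centred Gaussian walk $S$. Using (Q4) in each leaf, for any real $w$ we get
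$$\mathbb P(\max Y\ge2l\log2+m_r-w)\le e^{-b}+C\,\mathbb E\Big[e^{S_l}\big(1\wedge e^{-\frac32(S_l-w)}\big);\ \min_{i\le l}S_i\ge-b\Big].$$
By (Q5), the last term is at most $C(1+b)(1+b+|w|)e^w(1+l)^{-3/2}$.

Take $b=|w|+2\log(2+l)$ and write $\chi(w)=(1+w^2)e^w$. Since $\int_{-\infty}^w\chi\le C\chi(w)$, the comparison (5) gives
$$\mathbb P\big(\max_{\rm layer}(h-\xi_{z,M})\ge2l\log2+m_r-w\big)\le C\chi(w)\frac{\log^2(2+l)}{(1+l)^{3/2}}.\tag{18}$$

*Step 2: summing over layers.* Write $M=2^J$. The threshold $m_M-w_0$ corresponds in (18) to
$$w=w_0+\frac34\log\frac{2\vee\log M}{2\vee\log r}.$$
For $l\le J/2$, the difference $w-w_0$ is bounded. The layers with $l>J/2$ contribute at most
$$C\chi(w_0)\frac{\log^4(2+J)}{J^{3/2}}\sum_{l\le J}\Big(\frac J{J-l+1}\Big)^{3/4}\le C\chi(w_0)\frac{\log^4(2+J)}{J^{1/2}}.$$
Thus, for the union of the layers with $l\ge l_0$,
$$\mathbb P\big(\max(h-\xi_{z,M})\ge m_M-w_0\big)\le C\chi(w_0)(1+l_0)^{-0.49}.\tag{19}$$

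*Step 3: summing over $M$.* For $b\ge1$, let $\mathcal B_b$ be the event that $\xi_{z,M}\le b+j_M/2$ for all $z$ and $M$. By (12), $\mathbb P(\mathcal B_b^c)\le Ce^{-cb}$. Also $m_N-m_M\ge\frac32j_M-C$.

So on $\mathcal B_b$, a vertex of $V_{z,M}$ with $h(x)\ge m_N+y$ meets the threshold in (19) with $w_0=b-y-j_M+C$. For this value,
$$\chi(w_0)\le C\chi(b-y)e^{-j_M/2}.$$
If $d_x\le Ne^{-k}$, then either $j_M>k/2$ or the layer of $x$ has $l\ge k/2$. Summing (19) gives
$$\mathbb P\big(\max_{d_x\le Ne^{-k}}h\ge m_N+y\big)\le Ce^{-cb}+C\chi(b-y)(1+k)^{-0.49}.\tag{20}$$
The same sum bounds the maximum over $V_N$, with the last factor replaced by $1$. It also bounds the maximum over $\{\rho_x\le Ne^{-k}\}$, with the last factor replaced by $e^{-k/2}$.

*Step 4: the partition.* Make the following choices, with $C_2$ large compared with $g_3/n$.

| $i$ | $V^i$ | $g_i$ | $a_i$ |
|---|---|---|---|
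| 3 | $\{\rho_x\le Ne^{-\sqrt n}\}$ | $Cn$ | $m_N-C_2\log n$ |
| 2 | $\{d_x\le Ne^{-n^{3/4}}\}\setminus V^3$ | $2n+C\sqrt n$ | $m_N-\frac13\log n$ |
| 1 | all other vertices | $n+Cn^{3/4}$ | $m_N$ |

The bounds on $G$ follow from (13). The quantity $\frac12a_i^2+\frac12g_i\log g_i$ equals $t_N(0)+o(n)$ for $i=1$, and $2n^2-\frac76n\log n+O(n)$ for $i=2$. For $i=3$ it is at most $t_N(1)$ by the choice of $C_2$. So (17) holds.

For $i=2,3$, use Step 3 with $b=\log\log n+y_+/2$. Since $0.49\cdot\frac34>\frac13$, we obtain
$$\mathbb P(\max_{V^i}h\ge a_i+y)\le o(1)\,e^{-cy},$$
uniformly for $y$ bounded below. This proves (a) and (b) for these two sets.

For $i=1$, Step 3 with $b=1+y/2$ gives (a). For (b), choose $b$ and then $k$ so that (20) is small. On $\{d_x>Ne^{-k}\}$ the bounds (15) hold, so (Q4) and (5) apply as in case (P).

*Step 5: proof of (c).* For a piece of a layer, put $\Sigma(Y)=\sum_xe^{2(Y(x)-2\log M)}$. By subadditivity of the square root and Jensen's inequality,
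$$\mathbb E\,\Sigma(Y)^{1/2}\le\sum_v\mathbb Ee^{-U(v)}\Big(r^{-4}\,\mathbb E\sum_xe^{2\phi_v(x)}\Big)^{1/2}\le C.$$
By (4) and the inequality $\log(1+u)\le\sqrt u$, we get $\mathbb P(\Sigma(h-\xi_{z,M})\ge n^6)\le Cn^{-3}$. There are $O(n^2)$ pieces in total.

Take $b=C\log n$ so that $\mathbb P(\mathcal B_b^c)\le C/n$. On $\mathcal B_b$, each vertex counted in (c) contributes at least $n^{-C}$ to the sum of its piece. This proves (c). ∎

## 7. The upper tail and small sets

**Proposition 11.** Uniformly in the starting point, $\mathbb P(\tau_N>s)\le Ce^{-cs}$ for $s\ge0$. Moreover, for each fixed $s\in\mathbb R$,
$$\lim_{\delta\to0}\limsup_{N\to\infty}\ \sup_{A\subset V_N,\ |A|\le\delta N^2}\mathbb P\Big(\max_{x\in A}H_x>\frac{|E_N|}\pi t_N(s)\Big)=0.\tag{21}$$

*Proof.* In cases (F) and (P) we can use two fixed disjoint choices of $B$. So it suffices to treat sets $A$ that avoid a fixed $B$.

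Apply Theorem 3 to $A\cap V^i$, with $g=g_i$ and $a=a_i+y+1$, where $y\ge-\log n$. By Proposition 10(c), for a suitable $p$ we have $\mathbb P(\mathcal N\ge g^p)\le C/n$. Hence
$$\sqrt g\,\mathbb P(\mathcal N\ge g^p)\le C\,\mathbb P(\mathcal N\ge1)^{1/2}.$$
By (17), the probability that $A\cap V^i$ is not covered at root time $t_N(1)+a_i(y+1)+\frac12(y+1)^2$ is therefore at most
$$C\,\mathbb P\big(\max_{A\cap V^i}h\ge a_i+y\big)^{1/2}.$$
Proposition 10(b) now gives (21) in root time. Proposition 10(a), with $y=cs$, gives the tail bound in root time for $s\le C_1n$, for any fixed $C_1$.

Use Lemma 9(i) with one fixed square $K$. For times in $[0,Cn^2]$ it gives
$$\mathbb P\big(\Theta^{\rm ro}(t_N(s-s'))\ge\Theta^{\rm re}(t_N(s))\big)\le Ce^{-s'/2}.$$
Take $s'$ to be a large constant to get (21), and $s'=s/2$ to get the tail bound for $s\le C_1n$.

Finally, all mean hitting times are $O(N^2n)$. The Markov property and a union bound give $\mathbb P(\tau_N>s)\le CN^2e^{-cs}$. This suffices for $s\ge C_1n$ when $C_1$ is large. ∎

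## 8. Proof of Theorem 1(a)

It suffices to treat an arbitrary sequence of starting points $x_0$. Passing to a subsequence, we may assume that $x_0/N$ converges or that $x_0$ is always the wired vertex.

Fix a small $\delta>0$. Choose $K\subset\mathcal D$ as in §5.3, with three further requirements:

* all squares of $\mathcal D$ have the same side $\epsilon\le\delta$;
* their closures avoid the limit of $x_0/N$;
* $\operatorname{Leb}(\Omega\setminus K)\le\delta$.

In cases (F) and (P), place $B$ in the remaining space. Let $D$ consist of translates of $S_M$, where $M=\lfloor\epsilon N\rfloor$. Put
$$A_j^N=\mathbb Z^2\cap N(A_j\cap K).$$
By (21), requiring only the sets $A_j^N$ to be covered changes the probability in (a) by an amount that vanishes as $N\to\infty$ and then $\delta\to0$. Until Step 4, $\delta$ is fixed, and only constants written $C_\Omega$ are independent of it.

Put $a=m_N+\sqrt{\log n}$ and $t_*=a^2/2$. Apply Proposition 4 with $b=n/4$, and with $\Gamma$ the union of the lattice circuits surrounding the squares of $D$. By (15), whenever $a\ge\frac74n$,
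$$\mathbb P(\mathcal A^c)\le C|\Gamma|N^{-9/8}.\tag{22}$$
Also $\mathbb E|f(x_0)/a-1|=O(n^{-1/2})$.

So, under a coupling that succeeds with probability $1-o(1)$, the field $\Lambda=L_{t_*}+\ell$ on $D$ is the occupation field of a Poisson process with intensity $\nu_{a+\varphi}$. Here $\varphi$ has the law in Lemma 8. We make this construction independently of the excursions after root time $t_*$.

Define
$$t_j=t_N(s_j-2\bar\varphi).$$
With probability tending to one, $0<t_j-t_*\le n\log n$ for all $j$.

**Step 1: the clocks.** By (3) and (16), $\bar\ell=O_{\mathbb P}(1)$. Given $\varphi$, the average $\bar\Lambda$ has mean
$$\tfrac12\overline{(a+\varphi)^2}=t_*+2n\bar\varphi+o_{\mathbb P}(n).$$
Since $\sum_yG^D(x,y)\le CM^2$, its conditional variance is at most $C_\Omega\epsilon^2n^2$ with probability tending to one. By Lemma 9(ii), the later increment of $\Theta^{\rm ro}$ equals $t_j-t_*+o_{\mathbb P}(n)$.

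Combine these facts with Lemma 9(iii) and Chebyshev's inequality. Outside an event of probability $C_\Omega k\sqrt\delta+o(1)$, for every $j$,
$$\Theta^{\rm ro}(t_j-\delta^{1/4}n)<\Theta^{\rm re}(t_N(s_j))<\Theta^{\rm ro}(t_j+\delta^{1/4}n).\tag{23}$$

**Step 2: the loops do not matter.** Let $y_j$ be the last vertex of $A_j^N$ visited by the walk. It is independent of $\ell$. By (3) and (16), $\mathbb P(\ell(y_j)>0)=O(1/n)$.

If $\ell(y_j)=0$, then declaring the support of $\ell$ to be visited from the start does not change the cover time of $A_j^N$. We may therefore use $\Lambda$ in place of $L_{t_*}$.

**Step 3: the last clusters.** We have $a-m_M\to\infty$, and $\varphi$ is locally tight. By Lemma 5, with probability tending to one,
$$m_Me_1\le e_{a+\varphi}\le(a+\log n)e_1\quad\text{on }K_N.$$
Consequently,
$$\nu^{K_N}_{a+\varphi}=\nu^{K_N}_{m_M}+\nu',\qquad0\le\nu'\le Cn\log n\;\nu_1^{K_N}.$$
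The first summand is realised by wired walks in the squares of $D$, run until root time $m_M^2/2$. These walks are independent of each other and of $\varphi$. By (Q7) and the scaling in (Q6), their unvisited clusters satisfy
$$n^{-1/2}\sum_C\delta_{x_C/N}\Longrightarrow\kappa\epsilon^{-4}Z^{\mathcal D},\tag{24}$$
where $Z^{\mathcal D}$ is the chaos of $\mathfrak h^{\mathcal D}$.

Condition on these walks and on $\varphi$. By tightness, we may assume that $\varphi$ is bounded on $K_N$ and that $O(\sqrt n)$ clusters meet $K_N$.

What remains is a Poisson process, whose intensity we call $\Pi$. It consists of the $\nu'$-paths and of the excursions at root times in $(t_*,\max_jt_j]$. Say that one of its paths *marks* $x\in A_j^N$ if it visits $x$ and, in the case of an excursion, occurs by root time $t_j$.

By (10) and (16), uniformly in $x\in A_j^N$,
$$\begin{aligned}\lambda(x):=\Pi(\text{mark }x)&=\frac{(a+\varphi(x))^2-m_M^2}{2G^D(x,x)}+\frac{t_j-t_*}{G(x,x)}\\&=\tfrac12\log n+s_j+2(\varphi(x)-\bar\varphi)-4\log\epsilon+o(1).\end{aligned}\tag{25}$$

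Let $r=(\log M)^\beta$. An excursion that hits $x\in K_N$ accumulates there an exponential local time of mean $n+O(1)$. This is less than $Cr^2$ with probability $O(r^2/n)$. By (15), a given vertex within distance $e^r$ is missed during the first $Cr^2$ units of local time at $x$ with probability at most $e^{-3r}$. Both statements hold for $\mathsf n$ and for $\mathsf n^D$. Hence
$$\Pi\big(\text{mark }x\text{ but miss a vertex of }K_N\text{ within distance }e^r\big)\le Cr^2\log n/n=o(1).\tag{26}$$

Similarly, $\mathsf n(\text{hit }x\text{ and }y)\le2G(x,y)/(G(x,x)G(y,y))$, and the analogous bound holds for $\mathsf n^D$. So for $|x-y|\ge Me^{-r}$,
$$\Pi(\text{mark }x\text{ and }y)\le Cr\log n/n=o(n^{-1/2}).\tag{27}$$

Call a cluster *regular* if it is contained in some $A_j^N$. The limit in (24) does not charge the boundaries of the sets $A_j\cap K$. So the rest of the unvisited part of $A_j^N$ is a union of $o_{\mathbb P}(\sqrt n)$ sets of diameter at most $e^r$. By (25) and (26), each of these fails to be completely marked with probability $O(n^{-1/2})$. We may ignore them.

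For a regular cluster $C$, let $E_C$ be the set of paths that mark $x_C$. Let $E_C'\subset E_C$ consist of those that mark all of $C$ and mark no representative of another regular cluster. The sets $E'_C$ are disjoint. By (26) and (27), $\Pi(E_C')=\lambda(x_C)-o(1)$.

The event that all regular clusters are completely marked lies between the event that every $E'_C$ is hit and the event that every $E_C$ is hit. The probabilities of these two events differ by at most
$$\sum_C\big(e^{-\Pi(E'_C)}-e^{-\lambda(x_C)}\big)=o(1).$$
The conditional covering probability is therefore
$$\prod_C\big(1-e^{-\Pi(E'_C)}\big)+o(1)=\exp\Big(-\sum_Ce^{-\lambda(x_C)}\Big)+o(1).$$

By (24), (25) and Lemma 8, the last sum converges in law to
$$\kappa\sum_je^{-s_j}\int_{A_j\cap K}e^{-2(\Phi-\bar\Phi)}\,dZ^{\mathcal D}.$$
The field $\Phi-\bar\Phi$ is symmetric and independent of $Z^{\mathcal D}$, so we may reverse its sign. Since $Z=e^{2\Phi}Z^{\mathcal D}$ on $\mathcal D$, we conclude that
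$$\mathbb P\big(A_j^N\text{ is covered at root time }t_j\text{ for all }j\big)\to\mathbb E\exp\Big(-\kappa e^{-2\bar\Phi}\sum_je^{-s_j}Z(A_j\cap K)\Big).\tag{28}$$

**Step 4: letting $\delta\to0$.** We have $\bar\Phi=\bar{\mathfrak h}-\overline{\mathfrak h^{\mathcal D}}$. By (1) and the Poincaré inequality, these two terms have variances at most $C_\Omega\delta$ and $C_\Omega\epsilon^2$. So $\bar\Phi\to0$ in probability.

Let $\delta$ run through the powers of $\frac12$. By Borel–Cantelli, Lebesgue-almost every point of $\Omega$ lies in all but finitely many of the sets $K$. By (Q6), so does $Z$-almost every point. Hence $Z(A_j\cap K)\to Z(A_j)$ almost surely in $[0,\infty]$.

Now combine (21), (23) and (28), the last applied with $s_j\pm\delta^{1/4}$. This gives the limit in (a).

Positivity of $Z(\Omega)$ follows from (Q6). Finiteness follows from (a) with $A_1=\Omega$ and the upper tail in Proposition 11, by letting $s_1\to\infty$. ∎

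Step 3 also applies to the wired walk on $S_M$ itself, with $\Pi$ describing only its excursions after root time $m_M^2/2$. It shows that the probability that this walk covers the concentric square of side $M/2$ by root time $t_M(0)$ converges to
$$\mathbb E\exp\big(-\kappa Z^{(0,1)^2}([\tfrac14,\tfrac34]^2)\big)<1.\tag{29}$$

## 9. Proofs of Theorem 1(b) and Corollary 2

*Proof of Theorem 1(b).* The upper tail is in Proposition 11. For the lower tail, fix $B$. Let $s_0\le s\le n/4$, with $s_0$ a large constant, and put $k=\lceil\sqrt s\,\rceil$ and $M=\lfloor cN/k\rfloor$.

Let $D$ consist of $k^2$ translates of $S_M$ with disjoint surrounding circuits. Place them in the dilation of a fixed compact square of $\Omega$ that avoids $B$ and the starting point. One of two fixed squares will always do. In the $i$-th translate, let $K_i\subset K_i'\subset K_i''$ be the concentric squares of sides $M/2$, $3M/4$ and $7M/8$.

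Put $a=\sqrt{2t_N(-s)}$ and $a'=\sqrt{2t_M(0)}$. Then $a\ge\frac74n$, and
$$a'-a\ge s/2-C\log k-C\ge s/3.$$
By (22), Proposition 4 applies with error $O(N^{-c})$.

By (15), $\operatorname{Var}\varphi(x)\le\log k+C$ on $K_i''$. By harmonicity, $\max_{K'_i}|\varphi|$ is at most a constant times the average of $|\varphi|$ over $K_i''$. Jensen's inequality then gives $\mathbb E\exp(c\max_{K'_i}|\varphi|)\le Ck$.

By Lemma 5 and a union bound, outside an event of probability $Ce^{-cs}$ we have $e_{a+\varphi}\le a'e_1$ on every $K_i$. Given such a $\varphi$, the Poisson occupation fields on the $K_i$ are independent. Each is dominated by that of the wired walk at root time $t_M(0)$. By (29), they are all everywhere positive with probability at most $e^{-ck^2}$.

The weight $f(x_0)/a$ is bounded in $L^2$, and $\Lambda\ge L_{a^2/2}$. Hence
$$\mathbb P\Big(\bigcup_iK_i\text{ is covered at root time }t_N(-s)\Big)\le Ce^{-cs}+CN^{-c}\le Ce^{-c's}.$$
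Lemma 9(i) gives $\mathbb P(\tau_N\le-2s)\le Ce^{-cs}$ for $s\le n/4$. Since $\tau_N\ge-2n$ always, the bound holds for all $s$ after decreasing $c$. ∎

*Proof of Corollary 2.* In case (W), the wired vertex is visited last with probability tending to zero, by (21) and Theorem 1(b).

Let $A\subset\Omega$ have boundary of zero area. By Theorem 1(a), the pair $(\tau_N(A),\tau_N(\Omega\setminus A))$ converges in law. Given $Z$, the limit is a pair of independent Gumbel variables, shifted by $\log\kappa Z(A)$ and $\log\kappa Z(\Omega\setminus A)$. Ties have probability zero, so
$$\mathbb P(\tau_N\le s,\ x_N^*/N\in A)\to\mathbb E\Big[e^{-\kappa e^{-s}Z(\Omega)}\frac{Z(A)}{Z(\Omega)}\Big].$$
This is the stated joint law. By Theorem 1(b), every power of $\tau_N$ is uniformly integrable, so all moments converge. ∎
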